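\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\title{On full exceptional collections on anticanonical rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cone}{Cone}
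\DeclareMathOperator{\Perf}{Perf}

\begin{document}

\begin{abstract}
Bondal and Polishchuk conjectured that any two full exceptional collections in a triangulated category are related by mutations and shifts.
We study this conjecture for rational surfaces with a smooth anticanonical curve.
We first attach a genus-$1$ Hurwitz system to an exceptional collection and put it into normal form, using a theorem of Hayano on broken Lefschetz fibrations.
We then show that every exceptional collection of maximal length is full, and is standard up to mutations, shifts and an autoequivalence.
Finally we prove the conjecture whenever the $(-2)$-curves form disjoint chains, with no bound on the Picard number.
This extends the transitivity theorems of Kuleshov and Orlov for del Pezzo surfaces and of Ishii, Okawa and Uehara for $\FF_2$.
\end{abstract}

\maketitle

\section{Introduction}

Mutations define an action of the braid group on the full exceptional collections of a triangulated category.
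Bondal and Polishchuk \cite{BP} conjectured that this action is transitive up to shifts.
Chang, Haiden and Schroll \cite{CHS} found counterexamples among partially wrapped Fukaya categories, so the problem is to decide for which categories the conjecture holds.
Derived categories of rational surfaces are the classical test case.

Kuleshov and Orlov \cite{KO} proved the conjecture for del Pezzo surfaces.
Their argument depends on the positivity of the anticanonical class (see also \cite{Kul}), and later progress has gone in two directions.
Ishii, Okawa and Uehara \cite{IOU} conjectured transitivity for weak del Pezzo surfaces, where exceptional objects need not be shifts of sheaves, and proved it for the Hirzebruch surface $\FF_2$.
Krah \cite{Kr1} proved it for collections of line bundles on the blow-up of $\PP^2$ at nine very general points.
To our knowledge, transitivity for arbitrary full collections has not been established for any surface other than del Pezzo surfaces and $\FF_2$.

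A related conjecture of Kuznetsov \cite{KuzICM} predicts that an exceptional collection as long as a full one is itself full.
Krah \cite{Kr2} disproved it for the blow-up of $\PP^2$ at ten general points.
It holds for the surfaces treated in \cite{KO} and \cite{IOU}.
It also holds for blow-ups at very general points of a smooth cubic, since Borisov and Kemboi \cite{BoK} showed that these have no phantom subcategories.

We approach both conjectures through Hayano's work \cite{Ha} on genus-$1$ simplified broken Lefschetz fibrations.
His idea is to put a factorization of a \emph{parabolic} element of $SL(2,\ZZ)$ into a normal form, and then to read off the $4$-manifold block by block.
An exceptional collection gives a factorization of this kind when it is restricted to an anticanonical curve.
The blocks of its normal form correspond to a minimal rational surface and to a sequence of blow-ups.

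Throughout, surfaces are smooth, projective and defined over $\CC$.
Two exceptional collections are \emph{equivalent} if they are related by mutations and shifts.
The \emph{standard} collections are those given by Orlov's blow-up formula (Definition \ref{std}).
We prove the following.

\medskip
\noindent{\bf Main Theorem A.} {\it
Let $Y$ be a rational surface with a smooth curve $D\in|-K_Y|$, and let $\cE$ be an exceptional collection in $D^b(Y)$ whose length is the rank of $K_0(Y)$.
Then $\cE$ is full.
Moreover, $\cE$ is equivalent to $\Phi(\cS)$, where $\cS$ is a standard collection and $\Phi$ is an autoequivalence with $\Phi(\cO_y)\cong\cO_y$ for all $y$ in a Zariski neighborhood of $D$.}

\medskip
\noindent{\bf Main Theorem B.} {\it
Let $Y$ be a rational surface with a smooth anticanonical curve.
Suppose that every connected component of the union of the $(-2)$-curves of $Y$ is a chain, that is, a configuration of type $A_m$.
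Then any two full exceptional collections in $D^b(Y)$ are equivalent.
In particular, the Bondal--Polishchuk conjecture holds for the following surfaces.
\begin{itemize}
\item Blow-ups of $\PP^2$ at any number of very general points of a smooth cubic, including the blow-up at nine very general points.
\item Rational elliptic surfaces with a section and with irreducible fibers.
\item Weak del Pezzo surfaces whose anticanonical model has only singularities of type $A$, including all those of degree at least $5$.
\end{itemize}}

\begin{rem}
Restriction to an anticanonical curve is already used in \cite{BP} and \cite{KO}.
Its relation to factorizations in $SL(2,\ZZ)$ comes from mirror symmetry \cite{AKO,HT}, and the directed subcategories that we use are Seidel's \cite{Se}.
In the Grothendieck group, normal forms were obtained by Hille and Perling \cite{HP}, Perling \cite{Pe}, Kuznetsov \cite{Kuz}, Harder and Thompson \cite{HT} and Krah \cite{Kr1}.
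Thus Lemma \ref{numerical} is not new in substance.
The new step is the passage from the normal form back to the objects of $D^b(Y)$.
\end{rem}

In Section 3, we define the Hurwitz system of an exceptional collection and find a normal form for the restriction of the collection to $D$.

In Section 4, we show that the standard collections form a single equivalence class, which is preserved by spherical twists along $(-2)$-curves.
At the end of that section we rebuild the surface from the normal form and prove Main Theorem A.

In Section 5, we analyze the autoequivalence $\Phi$ and prove Main Theorem B.
We close by explaining what is missing for other configurations of $(-2)$-curves.

\section{Preliminaries}

All functors are derived.
We write $\Hom^*(E,F)=\bigoplus_k\Hom(E,F[k])[-k]$ and $\ext^1=\dim\Ext^1$.
A $(-k)$-curve is a smooth rational curve of self-intersection $-k$.

\subsection{Exceptional collections}

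A sequence $(E_1,\ldots,E_n)$ in $D^b(Y)$ is an \emph{exceptional collection} if $\Hom^*(E_j,E_j)=\CC$ for all $j$ and $\Hom^*(E_k,E_j)=0$ for $j<k$.
It is \emph{full} if it generates $D^b(Y)$.
A \emph{left mutation} replaces an adjacent pair $(E,F)$ by $(L_EF,E)$, where
\[
L_EF=\Cone(\Hom^*(E,F)\otimes E\to F).
\]
Its inverse is a \emph{right mutation}.
We write $\sim$ for the relation generated by mutations and by shifts of individual members.
For a full collection it is well known \cite{BP} that
\begin{equation}\label{helix}
(E_1,\ldots,E_n)\sim(E_2,\ldots,E_n,E_1(-K_Y)).
\end{equation}

\begin{lem}\label{one}
If two full exceptional collections become the same sequence after one member is deleted from each, then they are equivalent.
\end{lem}

\begin{proof}
In each collection, move the deleted member to the last place by right mutations.
The other members do not change.
The new last member is an exceptional generator of the left orthogonal of the common sequence, so it is determined up to shift.
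\end{proof}

If $Y$ is rational, then $K_0(Y)$ is free of rank $n=12-K_Y^2$ and the Euler form $\chi$ is unimodular.
Hence the classes of any exceptional collection of length $n$ form a basis of $K_0(Y)$.

\subsection{Hurwitz systems}

For $v=(r,d)$ and $v'=(r',d')$ in $\ZZ^2$, put $\chi(v,v')=rd'-dr'$ and $t_v(v')=v'-\chi(v,v')v$.
Acting on column vectors, we have
\[
X_1=t_{(0,1)}=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
X_2=t_{(1,0)}=\begin{pmatrix}1&-1\\0&1\end{pmatrix}.
\]
Put $U_m=t_{(1,m)}=X_1^mX_2X_1^{-m}$.

A \emph{Hurwitz system} is a finite sequence $W$ of matrices $t_v$ with $v$ primitive, that is, of conjugates of $X_1$.
Its product is denoted by $w(W)$.
An \emph{elementary transformation} replaces an adjacent pair $(P,Q)$ by $(PQP^{-1},P)$ or by $(Q,Q^{-1}PQ)$.
The Hurwitz systems of genus-$1$ simplified broken Lefschetz fibrations are, up to conjugation, exactly those with $w(W)=\pm X_1^m$.

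\begin{thm}[{\cite[Theorem 3.11]{Ha}}]\label{hayano}
Suppose that $w(W)=\pm X_1^m$.
Then elementary transformations and simultaneous conjugations change $W$ into a system $(X_1,\ldots,X_1,U_{m_1},\ldots,U_{m_s})$ whose product is again a power of $X_1$ up to sign.
\end{thm}

\begin{thm}[\cite{Mo}]\label{moishezon}
If $w(W)=I$, then elementary transformations alone change $W$ into $(X_1,X_2,\ldots,X_1,X_2)$.
\end{thm}

\subsection{Fourier--Mukai functors}

We use the following standard facts.
For (F1) and (F2) see \cite[Chapters 3--6]{Hu}.
For (F3) see \cite{BM} and \cite{Mu}.

\begin{enumerate}[(F1)]
\item The category $D^b(Y)$ is indecomposable.
A point $y$ lies in $\Supp G$ if and only if $\Hom^*(\cO_y,G)\neq0$.
An object splits according to the connected components of its support.
An object supported at one point, with endomorphism algebra $\CC$ and no negative self-extensions, is a shifted skyscraper sheaf.

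\item Let $\Phi:D^b(Y')\to D^b(Y)$ have kernel $\cP$.
Then $\Supp\Phi(\cO_{y'})$ is the fiber of $\Supp\cP$ over $y'$.
The set $V$ of points $y\in Y$ for which $\cP|_{Y'\times\{y\}}$ is a skyscraper sheaf of length one is open.
Over $V$, the kernel is a line bundle on the graph of a morphism $V\to Y'$.
An autoequivalence sending every $\cO_y$ to a shifted skyscraper sheaf is composed of a shift, an automorphism and a line bundle twist.

\item On a surface, $\sum_j\ext^1(H^j(G),H^j(G))\le\ext^1(G,G)$ for every object $G$.
If $0\to F_1\to F\to F_2\to0$ is an exact sequence of sheaves with $\Hom(F_1,F_2)=\Ext^2(F_2,F_1)=0$, then
\[
\ext^1(F_1,F_1)+\ext^1(F_2,F_2)\le\ext^1(F,F).
\]
\end{enumerate}

If $C$ is a $(-2)$-curve and $S=\cO_C(k)$, the \emph{spherical twist}
\[
T_S(G)=\Cone(\Hom^*(S,G)\otimes S\to G)
\]
is an autoequivalence \cite{ST}.
It fixes the objects supported away from $C$.
Let $D^b_Z(Y)$ denote the subcategory of objects supported on $Z$.

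\begin{thm}[{\cite[Key Proposition]{IU}}]\label{IU}
Let $Z\subset Y$ be a chain of $(-2)$-curves and $\Phi$ an autoequivalence of $D^b_Z(Y)$.
Then the group generated by the twists $T_{\cO_C(k)}$ with $C\subset Z$ contains an element $\Psi$ such that $\Psi\Phi(\cO_y)$ is a shifted skyscraper sheaf for every $y\in Z$.
\end{thm}

\section{Normal forms}

In this section $Y$ is a rational surface, $i:D\to Y$ is a smooth anticanonical curve, and $n=12-K_Y^2$.
The curve $D$ is connected because $H^1(Y,K_Y)=0$, and it has genus $1$.

\begin{thm}\label{normal}
Every exceptional collection of length $n$ in $D^b(Y)$ is equivalent to one whose restriction to $D$ has one of the following forms:
\begin{enumerate}[(a)]
\item $(L,\ L\otimes A,\ L\otimes A^{2},\ \cO_{p_1},\ldots,\cO_{p_{n-3}})$, with $\deg A=3$;
\item $(L,\ L\otimes A,\ L\otimes B,\ L\otimes A\otimes B,\ \cO_{p_1},\ldots,\cO_{p_{n-4}})$, with $\deg A=\deg B=2$.
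\end{enumerate}
Here $L,A,B$ are line bundles on $D$, and the points $p_j\in D$ need not be distinct.
\end{thm}

We prepare three lemmas.
The first two are well known.

\begin{lem}\label{restrict}
If $(E,F)$ is an exceptional pair, then restriction gives an isomorphism $\Hom^*(E,F)\cong\Hom^*(i^*E,i^*F)$.
If $E$ is exceptional, then $i^*E$ is a shift of a simple vector bundle or of some $\cO_p$, and its rank and degree are coprime.
\end{lem}

\begin{proof}
Apply $\Hom^*(E,-)$ to the triangle $F(K_Y)\to F\to i_*i^*F$.
By Serre duality, $\Hom^k(E,F(K_Y))$ is dual to $\Hom^{2-k}(F,E)$.
This proves the first claim.
For $F=E$ the same sequence gives $\Hom(i^*E,i^*E)=\CC$.
A complex on a smooth curve is the sum of its shifted cohomology sheaves, so $i^*E$ is a shift of a simple sheaf.
Such a sheaf has coprime rank and degree by Atiyah's classification \cite{At}.
\end{proof}

Let $\cE=(E_1,\ldots,E_n)$ be an exceptional collection, and let $v_j\in\ZZ^2$ be the rank and degree of $i^*E_j$.
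We call $W_\cE=(t_{v_1},\ldots,t_{v_n})$ the \emph{Hurwitz system of $\cE$}.
Shifts do not change it.
By Lemma \ref{restrict}, mutations of $\cE$ induce exactly the elementary transformations of $W_\cE$.
The matrix $t_{v_j}$ lifts to the automorphism
\[
\tau_j(x)=x-\chi(i^*E_j,x)[i^*E_j]
\]
of $K_0(D)=\ZZ\oplus\Pic(D)$.

\begin{lem}\label{monodromy}
For $x\in K_0(D)$ we have $\tau_1\cdots\tau_n(x)=x\otimes\cO_D(-D)$.
In particular, $w(W_\cE)=X_1^{n-12}$.
\end{lem}

\begin{proof}
Put $e_j=[E_j]$.
We have $\tau_1\cdots\tau_n(x)=x-\sum_jc_j\,i^*e_j$, where by Lemma \ref{restrict}
\[
c_j=\chi\Bigl(i^*e_j,\ x-\sum_{k>j}c_k\,i^*e_k\Bigr)=\chi(e_j,i_*x)-\sum_{k>j}c_k\chi(e_j,e_k).
\]
This says that $\chi(e_j,\ i_*x-\sum_kc_ke_k)=0$ for every $j$.
Since the $e_j$ form a basis, $i_*x=\sum_kc_ke_k$.
Thus $\tau_1\cdots\tau_n(x)=x-i^*i_*x=x\otimes\cO_D(-D)$.
Finally, $\deg\cO_D(-D)=n-12$.
\end{proof}

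\begin{lem}\label{numerical}
Let $W$ be a Hurwitz system of length $n$ with $w(W)=X_1^{n-12}$.
Then elementary transformations change $W$ into
\[
(U_m,U_{m+3},U_{m+6},X_1,\ldots,X_1)\quad\text{or}\quad(U_m,U_{m+2},U_{m+2},U_{m+4},X_1,\ldots,X_1)
\]
for some integer $m$.
\end{lem}

In the notation of \cite{Ha}, these systems are made of the blocks $T_3$ and $S_r$, or of $T_2$, $T_2$ and $S_r$.

\begin{proof}
The following are elementary transformations:
\begin{gather*}
(X_1,U_m)\to(U_{m+1},X_1),\qquad (U_m,U_{m+1})\to(U_{m+1},X_1),\\
(U_m,U_{m+2})\to(U_{m+2},U_{m+4}).
\end{gather*}

If $n\ne12$, apply Theorem \ref{hayano}.
The total conjugation used there preserves the fixed line of $X_1^{n-12}$, so it is conjugation by some $\pm X_1^k$.
This preserves the form of the result, and we may omit it.
If $n=12$, apply Theorem \ref{moishezon} instead.
In both cases the first move above then brings $W$ to the form
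\[
(U_{m_1},\ldots,U_{m_s},X_1,\ldots,X_1).
\]
Choose such a form with $s$ minimal.
We have $U_{m_1}\cdots U_{m_s}=X_1^{s-12}$, and in particular $s\geq1$.

Put $m_{s+1}=m_1+12-s$ and $a_j=m_{j+1}-m_j$ for $1\le j\le s$.
Moving $U_{m_1}$ past the next $s-1$ entries turns it into $U_{m_{s+1}}$, so we may permute the $a_j$ cyclically.
The product relation reads $\prod_jX_2X_1^{a_j}=I$.
Put $b_j=a_j-2$.
Conjugating by $X_1$, we obtain
\[
\prod_{j=1}^s\begin{pmatrix}-b_j&-1\\1&0\end{pmatrix}=I,\qquad\sum_{j=1}^sb_j=12-3s.
\]

Starting from a positive basis $u_0,u_1$ of $\ZZ^2$, define $u_{j+1}=-b_ju_j-u_{j-1}$.
By the first equation this sequence has period $s$, and $\det(u_j,u_{j+1})=1$ for all $j$.
If such a sequence winds $k$ times around the origin, then $\sum b_j=12k-3s$ by \cite{PR}.
So $k=1$, and the $u_j$ span the fan of a smooth complete toric surface whose boundary curves have self-intersections $b_j$.
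By the classification of these surfaces \cite[\S2.5]{Fu}, one of the following cases occurs after a cyclic permutation.

\emph{Case 1}: $b_1=-1$.
Then $a_1=1$, and the second move followed by the first lowers $s$.
This contradicts minimality.

\emph{Case 2}: $s=3$ and $(b_j)=(1,1,1)$.
This gives the first form in the statement.

\emph{Case 3}: $s=4$ and $(b_j)=(0,e,0,-e)$.
Then $a_1=a_3=2$.
The third move and its inverse, applied to $(U_{m_3},U_{m_4})$, change $a_2$ by $\pm2$.
So we may assume that $a_2\in\{0,1\}$.
Minimality forces $a_2=0$, which gives the second form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
By the three lemmas, after mutations and shifts the restricted collection consists of three or four line bundles $L_j$ followed by skyscraper sheaves.
The degrees of the $L_j$ are those in Lemma \ref{numerical}.

Apply Lemma \ref{monodromy} to the class $x$ of a point.
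This class is fixed by line bundle twists, and by the $\tau_j$ that belong to skyscraper sheaves.
In the two cases we get
\[
x=x-[L_3]+2[L_2]-[L_1],\qquad x=x-[L_4]+[L_3]+[L_2]-[L_1].
\]
Taking determinants gives $L_1\otimes L_3\cong L_2^{2}$ and $L_1\otimes L_4\cong L_2\otimes L_3$, respectively.
\end{proof}

\section{Standard collections}

We first consider an arbitrary rational surface $Y$.
A \emph{ruling} is a morphism $Y\to\PP^1$ whose general fiber is a smooth rational curve.
We identify a ruling with its fiber class $f$.

\begin{defn}\label{std}
\emph{Standard collections} are defined inductively as follows.
\begin{enumerate}[(1)]
\item On $\PP^2$, the collections $(\cO(k),\cO(k+1),\cO(k+2))$ are standard.
\item On a Hirzebruch surface with a ruling $f$, the collections
\[
(\cO(a),\cO(a+f),\cO(b),\cO(b+f)),\qquad (b-a)\cdot f=1,
\]
are standard.
\item If $\pi:Y\to Y_1$ contracts a $(-1)$-curve $E$ and $\cS_1$ is standard on $Y_1$, then $(\pi^*\cS_1,\cO_E)$ is standard.
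\end{enumerate}
A collection obtained from (2) by repeated use of (3) is \emph{adapted} to the pull-back of $f$.
\end{defn}

These are full exceptional collections by the theorems of Beilinson and Orlov \cite{Or}.
Operation (3) sends equivalent collections to equivalent collections.

Let $\cG$ be the group of autoequivalences of $D^b(Y)$ generated by shifts, automorphisms, line bundle twists, and the twists $T_{\cO_C(k)}$ along $(-2)$-curves.

\begin{thm}\label{class}
The standard collections on a rational surface lie in one equivalence class, and $\cG$ preserves this class.
\end{thm}

The proof follows the classical Noether--Castelnuovo method.
The realization of birational links by mutations is familiar (compare \cite{KO,Kr1}), and the statement about spherical twists was proved for $\FF_2$ in \cite{IOU}.

We record two equivalences.
On $\PP^1\times\PP^1$, with rulings $f$ and $f'$, Lemma \ref{one} gives
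\begin{equation}\label{F0}
(\cO,\cO(f),\cO(f'),\cO(f+f'))\sim(\cO,\cO(f'),\cO(f),\cO(f+f')).
\end{equation}
On $\FF_1$, let $C$ be the $(-1)$-curve and $H$ the class of a line, so that $f=H-C$.
A left mutation and Lemma \ref{one} give
\begin{equation}\label{F1}
\begin{split}
(\cO,\cO(H),\cO(2H),\cO_C)&\sim(\cO,\cO(H),\cO(H+f),\cO(2H))\\
&\sim(\cO,\cO(f),\cO(H),\cO(H+f)).
\end{split}
\end{equation}

\begin{lem}\label{adapted}
All collections adapted to a ruling $f$ lie in one equivalence class $c(f)$.
\end{lem}

\begin{proof}
On a Hirzebruch surface, Lemma \ref{one} allows us to add $f$ to $a$ or to $b$.
Applying \eqref{helix} twice replaces $(a,b)$ by $(b,a-K_Y)$.
These moves and their inverses connect all pairs with $(b-a)\cdot f=1$.

In general we use induction on the Picard number.
The class of an adapted collection then depends only on the exceptional curve $E$ of the last blow-up.
Let $E'$ be another $(-1)$-curve in a fiber.
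If $E\cap E'=\emptyset$, contract both curves.
We obtain adapted collections $(\ldots,\cO_{E'},\cO_E)$ and $(\ldots,\cO_E,\cO_{E'})$, which are equivalent.

If $E$ meets $E'$, then $E+E'$ is a whole fiber.
When there is a second reducible fiber, we compare both $E$ and $E'$ with a $(-1)$-curve in it.
Otherwise, contracting either curve gives a Hirzebruch surface.
Choose a class $b$ with $b\cdot f=1$ and $b\cdot E=0$.
Then $(b-E)\cdot E'=0$.
Take the two adapted collections determined by $(0,b)$ and $(0,b-E)$, and mutate the last pair of each to the left.
The results are
\[
(\cO,\cO(f),\cO(b),\cO(b+E'),\cO(b+f)),\qquad(\cO,\cO(f),\cO(b-E),\cO(b),\cO(b+E')).
\]
They are equivalent by Lemma \ref{one}.
\end{proof}

\begin{lem}\label{noether}
Let $f$ be a ruling.
Let $\Gamma$ be either a general fiber of a different ruling, or a $(-2)$-curve with $\Gamma\cdot f\ge2$.
Then there is a ruling $f'$ with $c(f')=c(f)$ and $\Gamma\cdot f'<\Gamma\cdot f$.
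\end{lem}

\begin{proof}
Put $k=\Gamma\cdot f>0$.
Since $K_Y\cdot f=-2$, the $(-1)$-curves in a reducible fiber have total multiplicity at least $2$.
So one of them has intersection number at most $k/2$ with $\Gamma$.
Contracting such curves repeatedly, we obtain $\rho:Y\to\FF_e$.

Let $M=\rho(\Gamma)$, and let $E_j$ ($j\ge1$) be the total transforms of the exceptional curves.
The numbers $m_j=\Gamma\cdot E_j$ lie in $[0,k/2]$.
Write $M=-\frac k2K_{\FF_e}+\lambda f$.
Then
\[
\Gamma=-\tfrac k2K_Y+\lambda f+\sum_j(\tfrac k2-m_j)E_j.
\]
The pair $(\Gamma^2,K_Y\cdot\Gamma)$ is $(0,-2)$ or $(-2,0)$.
Intersecting with $\Gamma$ therefore gives $\lambda k\le\Gamma^2+\frac k2K_Y\cdot\Gamma<0$.
Let $C$ be a section with $C^2=-e$.
The hypotheses on $\Gamma$ ensure that $M$ is not a negative section, so
\[
0\le M\cdot C=\tfrac k2(2-e)+\lambda.
\]
Hence $e\le1$.

\emph{Case 1}: $e=0$.
Take $f'=\rho^*C$.
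Then $\Gamma\cdot f'=k+\lambda<k$, and $c(f')=c(f)$ by \eqref{F0}.

\emph{Case 2}: $e=1$.
Put $m_0=M\cdot C<k/2$ and $d=M\cdot H=k+m_0>3m_0$.
The inequalities $\Gamma^2\le0$ and $K_Y\cdot\Gamma\le0$ give
\[
\sum_{j\ge0}m_j^2\ge d^2,\qquad\sum_{j\ge0}m_j\le3d.
\]
So $m_j\ge d/3>m_0$ for some $j\ge1$.
Multiplicities do not increase under blowing up, so we may assume that $E_j$ comes from a point $p$ of $\FF_1$ itself.
We have $p\notin C$, since $m_j>M\cdot C$.

Thus $\rho$ factors through the blow-up of $\PP^2$ at two distinct points, with exceptional curves $C$ and $E_j$.
Take $f'=H-E_j$.
Then $\Gamma\cdot f'=d-m_j<k$.
On the two-point blow-up, the last two members of $(\cO,\cO(H),\cO(2H),\cO_C,\cO_{E_j})$ can be interchanged.
So $c(f')=c(f)$ by \eqref{F1}.
\end{proof}

\begin{lem}\label{twist}
Let $E,F$ be consecutive members of a full exceptional collection $\cE$.
Suppose that there is a triangle $E\to F\to S\to E[1]$, where $S$ is a shift of $\cO_C(k)$ for a $(-2)$-curve $C$.
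Then $T_S(\cE)\sim\cE$.
\end{lem}

\begin{proof}
If a member $G$ precedes $E$, then $\Hom^*(S,G)=0$.
If $G$ follows $F$, then $\Hom^*(G,S)=0$.
Since $S(K_Y)\cong S$, Serre duality again gives $\Hom^*(S,G)=0$.
So $T_S$ fixes all members other than $E$ and $F$.
Moreover, $\Hom^*(S,E)$ is spanned by the map $S\to E[1]$, whence $T_S(E)\cong F$.
Now apply Lemma \ref{one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
For $\PP^2$ the theorem follows from Lemma \ref{one}.
On any other surface, \eqref{F1} shows that each standard collection lies in some $c(f)$.
Apply Lemma \ref{noether} repeatedly to a general fiber of a second ruling.
The intersection number drops to zero, so we arrive at that ruling.
Hence all the classes $c(f)$ coincide.

This class is clearly preserved by shifts and automorphisms.
On minimal surfaces and on $\FF_1$ it is preserved by line bundle twists, by definition.
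In the situation of Definition \ref{std}(3), it is preserved by $\pi^*\Pic(Y_1)$ by induction, and by $K_Y$ because of \eqref{helix}.
These generate $\Pic(Y)$.

Let $C$ be a $(-2)$-curve.
By Lemma \ref{noether} there is a ruling $f$ with $C\cdot f\le1$.

\emph{Case 1}: $C\cdot f=1$.
Every reducible fiber contains a $(-1)$-curve disjoint from $C$.
Contracting such curves repeatedly, we reach $\FF_2$ with negative section $C$.
The standard collection $(\cO,\cO(f),\cO(C+f),\cO(C+2f))$ comes with the triangle
\[
\cO(f)\to\cO(C+f)\to\cO_C(-1).
\]

\emph{Case 2}: $C\cdot f=0$.
Contract $(-1)$-curves in the fiber containing $C$, disjoint from $C$, until some $(-1)$-curve $E$ of that fiber meets $C$.
Then $E\cdot C=1$.
Next contract $E$, and then the image of $C$.
This gives a standard collection ending in $(\cO_{C+E},\cO_E)$, with the triangle
\[
\cO_{C+E}\to\cO_E\to\cO_C(-1)[1].
\]

In both cases the triangle pulls back to $Y$ along a morphism which is an isomorphism near $C$.
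By Lemma \ref{twist}, $T_{\cO_C(-1)}$ preserves the standard class.
In both cases $Y$ also has a line bundle of degree $1$ on $C$.
Conjugating by its powers gives all the twists $T_{\cO_C(k)}$.
\end{proof}

We can now prove the first main theorem.

\begin{proof}[Proof of Main Theorem A]
We may assume that the restriction of $\cE=(E_1,\ldots,E_n)$ to $D$ is as in Theorem \ref{normal}.

\emph{Step 1}: We construct a standard collection with the same restriction.
In case (a), embed $D$ in $\PP^2$ by $A$ and take $(\cO,\cO(1),\cO(2))$.
In case (b) with $A\not\cong B$, embed $D$ in $\PP^1\times\PP^1$ by $(A,B)$ and take the left side of \eqref{F0}.
In case (b) with $A\cong B$, the double cover $D\to\PP^1$ defined by $A$ lies in the total space of $\cO_{\PP^1}(2)$.
This is the complement of the negative section $C$ in $\FF_2$, and we take $(\cO,\cO(f),\cO(C+f),\cO(C+2f))$.

In each case $D$ is an anticanonical curve.
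Blow up $p_1,p_2,\ldots$ successively on its strict transforms.
We obtain a surface $Y'$, an embedding $i':D\to Y'$ onto an anticanonical curve $D'$, and a standard collection $\cS=(E'_1,\ldots,E'_n)$ such that
\[
L\otimes i'^*E'_j\cong i^*E_j\quad\text{for all }j.
\]
Since $\cS$ is full of length $n$, we have $K_{Y'}^2=12-n=K_Y^2$.

\emph{Step 2}: We construct a functor.
Work with dg enhancements.
The \emph{directed category} of a sequence of objects keeps the morphism complexes from earlier to later objects, has endomorphisms $\CC\cdot\mathrm{id}$, and has no other morphisms.
Together with its functor to the ambient category, it depends up to quasi-equivalence only on the isomorphism classes of the objects \cite[Chapter I, \S5]{Se}.

Since $\cE$ is exceptional, its directed category is quasi-equivalent to the full dg subcategory on $\cE$.
By Lemma \ref{restrict}, $i^*$ induces a quasi-equivalence from this directed category to the directed category $\mathcal B$ of $i^*\cE$.
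The same holds for $\cS$ and $L\otimes i'^*$.
We obtain a fully faithful functor
\[
\Phi:\Perf(Y')\simeq\Perf(\mathcal B)\longrightarrow\Perf(Y)
\]
such that $\Phi(E'_j)\cong E_j$, and such that $i^*\Phi=L\otimes i'^*$ in the homotopy category of dg categories.

By To\"en's theorem \cite{To}, morphisms in that homotopy category between the categories $\Perf$ of smooth projective varieties correspond bijectively to isomorphism classes of kernels.
So $\Phi$ has a kernel $\cP$, and $\cP|_{Y'\times D}$ is the line bundle $L$ on the graph of $i'$.
By (F2) there are an open set $V\supset D$ in $Y$ and a morphism $g:V\to Y'$ extending $i'$, such that $\cP|_{Y'\times V}$ is a line bundle on the graph of $g$.
Thus, up to a line bundle twist,
\begin{equation}\label{local}
\Phi(\cO_{y'})|_V\cong g^*\cO_{y'}\qquad(y'\in Y').
\end{equation}

\emph{Step 3}: We show that $g$ is \'etale along $D$.
Suppose that $y\in V$ is isolated in its fiber.
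Near $y$, the complex $g^*\cO_{g(y)}$ is the Koszul complex of a regular sequence, so it is the structure sheaf of the fiber.
By \eqref{local} and (F1), this sheaf of finite length is a direct summand of $\Phi(\cO_{g(y)})$.
The endomorphism algebra of $\Phi(\cO_{g(y)})$ is $\CC$.
Hence
\begin{equation}\label{isolated}
g\text{ is \'etale at }y\quad\text{and}\quad\Phi(\cO_{g(y)})\cong\cO_y.
\end{equation}

The morphism $g$ is dominant, since otherwise the rational surface $V$ would dominate the elliptic curve $D'$.
So $g$ contracts only finitely many curves, and $D$ is not among them.
Thus \eqref{isolated} holds at a general point of $D$.
It follows that $g^*D'=D+R$, where $R$ is an effective divisor on $V$ not containing $D$.
Taking degrees on $D$ gives
\[
K_{Y'}^2=K_Y^2+\deg R|_D.
\]
By Step 1, $R$ is disjoint from $D$.
So a local equation of $D'$ pulls back to a local equation of $D$.
Since $g|_D$ is an isomorphism onto $D'$, the map $g$ is \'etale at every point of $D$.

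\emph{Step 4}: We prove that $\cE$ is full.
Let $\mathcal A$ be the subcategory generated by $\cE$, which is the image of $\Phi$.
By \eqref{isolated}, it contains $\cO_y$ for every $y\in D$.
So every $G\in\mathcal A^\perp$ is supported away from $D$, and therefore $G(K_Y)\cong G$.
By Serre duality, $\Hom^*(G,\mathcal A)=0$ as well.
Thus $D^b(Y)=\mathcal A\oplus\mathcal A^\perp$, and $\mathcal A^\perp=0$ by (F1).
Hence $\Phi$ is an equivalence.

\emph{Step 5}: We show that $g$ extends to an isomorphism $Y\cong Y'$.
Let $V_0\supset D$ be the \'etale locus of $g$.
By \eqref{isolated}, $g$ is injective on $V_0$.
So it identifies $V_0$ with a neighborhood of $D'$.

Let $\omega$ and $\omega'$ be rational $2$-forms with divisors $-D$ and $-D'$.
The rational function $g^*\omega'/\omega$ is regular on $V_0$.
The generic point of a curve in $Y\setminus V_0$ is mapped outside $g(V_0)$, to a point where $\omega'$ is regular.
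So this function has no poles on $Y$, and it is a nonzero constant.
In particular $g^*\omega'$ vanishes along no curve, and the birational map $g$ contracts no curve.
By symmetry neither does its inverse, so $g$ is an isomorphism.

Identify $Y'$ with $Y$ by $g$.
Then $\cE=\Phi(\cS)$, and $\Phi(\cO_y)\cong\cO_y$ for all $y\in V_0$.
\end{proof}

\section{Proof of Main Theorem B}

Let $Y$ be as in Main Theorem B, with a smooth anticanonical curve $D$.
Let $Z$ be the union of its $(-2)$-curves, which is disjoint from $D$.
Disjoint chains span a negative definite lattice, so $Z$ has finitely many components.
Our use of Theorem \ref{IU} follows \cite{IU} and \cite{BrP}.
Here $-K_Y$ need not be big, and we first deal with the other curves disjoint from $D$.

\begin{lem}\label{count}
Let $F$ be a sheaf supported away from $D$.
If $\Supp F$ contains $k$ irreducible curves not contained in $Z$, then $\ext^1(F,F)\ge2k$.
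\end{lem}

\begin{proof}
Let $\Gamma$ be one of these curves.
We have $K_Y\cdot\Gamma=0$, and $\Gamma$ is not a $(-2)$-curve.
So $\Gamma^2\ge0$ by adjunction.

Let $F_1\ne0$ be the largest subsheaf of $F$ supported on $\Gamma$, and put $F_2=F/F_1$.
Then $\Hom(F_1,F_2)=0$.
Since $K_Y$ is trivial away from $D$, Serre duality gives $\Ext^2(F_2,F_1)=0$.
The class $c_1(F_1)$ is a multiple of $\Gamma$, so Riemann--Roch gives
\[
\ext^1(F_1,F_1)=2\dim\Hom(F_1,F_1)+c_1(F_1)^2\ge2.
\]
The support of $F_2$ contains the other $k-1$ curves.
The claim follows from (F3) by induction.
\end{proof}

\begin{lem}\label{support}
Let $\Phi$ be an autoequivalence of $D^b(Y)$ fixing $\cO_y$ for all $y$ in a neighborhood of $D$.
If $y\notin Z$, then $\Phi(\cO_y)$ is a shift of $\cO_y$.
If $y\in Z$, then $\Phi(\cO_y)$ is supported on the connected component of $Z$ containing $y$.
\end{lem}

\begin{proof}
We may assume that $y\notin D$.
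Put $P=\Phi(\cO_y)$.
For $z\in D$ we have $\Hom^*(\cO_z,P)=\Hom^*(\cO_z,\cO_y)=0$, so $P$ is supported away from $D$.
Its support is connected by (F1).
The support of the kernel of $\Phi$ is closed and contains a dense subset of the diagonal, so $y\in\Supp P$ by (F2).

We have $\ext^1(P,P)=2$.
By (F3) and Lemma \ref{count}, there is at most one pair $(j,\Gamma)$ such that $\Gamma\not\subset Z$ is an irreducible curve in $\Supp H^j(P)$.
Suppose that there is one.
All skyscraper sheaves have the same class in $K_0(Y)$, and $\Phi$ fixes some of them, so $c_1(P)=0$.
Hence a positive multiple of $\Gamma$ is numerically equivalent to a divisor supported on $Z$.
This is impossible, because $\Gamma^2\ge0$, the class of $\Gamma$ is nonzero, and $Z$ is negative definite.

Thus $\Supp P$ is either $\{y\}$ or a connected subset of $Z$ containing $y$.
The lemma follows from (F1).
\end{proof}

\begin{proof}[Proof of Main Theorem B]
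Let $\cE$ be a full exceptional collection.
By Main Theorem A, $\cE\sim\Phi(\cS)$, where $\cS$ is standard and $\Phi$ satisfies the hypothesis of Lemma \ref{support}.
That lemma also applies to $\Phi^{-1}$.

Let $Z_0$ be a connected component of $Z$.
If $G$ is supported on $Z_0$ and $y\notin Z_0$, then
\[
\Hom^*(\cO_y,\Phi^{\pm1}G)=\Hom^*(\Phi^{\mp1}\cO_y,G)=0.
\]
So $\Phi$ restricts to an autoequivalence of $D^b_{Z_0}(Y)$.

Apply Theorem \ref{IU} to each component, and let $\Psi\in\cG$ be the product of the resulting elements.
Twists along one component do not move objects supported away from it.
Therefore $\Psi\Phi$ sends every skyscraper sheaf to a shifted skyscraper sheaf.
By (F2) we have $\Psi\Phi\in\cG$, and so $\Phi\in\cG$.
Theorem \ref{class} now shows that $\cE$ lies in the standard class.

It remains to check the listed surfaces.
For very general points of a smooth cubic, the map $\Pic(Y)\to\Pic(D)$ is injective, so there are no $(-2)$-curves.
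On a rational elliptic surface with a section, a general fiber is anticanonical, and every $(-2)$-curve is a component of a reducible fiber.
On a weak del Pezzo surface, a general anticanonical divisor is smooth, and the $(-2)$-curves are the curves contracted in the anticanonical model.
In degree at least $5$ they form a subsystem of the root system $A_4$.
\end{proof}

\begin{rem}
Main Theorem A and Theorem \ref{class} place no condition on the $(-2)$-curves.
Consequently the Bondal--Polishchuk conjecture holds up to autoequivalences on every rational surface with a smooth anticanonical curve.
We do not prove the conjecture itself when $Z$ has a component that is not a chain.
For weak del Pezzo surfaces, the only missing input is the analogue of Theorem \ref{IU} in types $D$ and $E$.
We also do not address the other conjectures of \cite{IOU}, which concern single exceptional objects and the completion of shorter collections.
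\end{rem}

The following statement is in the spirit of Uehara's conjecture on autoequivalences of surfaces \cite{Ue}.
By Main Theorem A and Theorem \ref{class}, it would remove the hypothesis on $(-2)$-curves from Main Theorem B.

\begin{conj}
Let $Y$ be a rational surface with a smooth anticanonical curve $D$.
Every autoequivalence of $D^b(Y)$ that fixes the skyscraper sheaves in a neighborhood of $D$ belongs to $\cG$.
\end{conj}

\end{document}
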